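# Localization for aperiodic potentials taking finitely many values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every half-line Schrödinger operator whose potential takes finitely many values, and is not extremely close to piecewise periodic, has pure point spectrum for almost every boundary condition. No randomness, stationarity or large coupling is assumed. The theorem applies to the indicator of the primes and to the Möbius and Liouville functions. Zlatoš's geometrically sparse potentials fall outside its hypothesis. For them we determine the exact spectral dimension and the mobility edge, without randomization and for all parameters.

## 1. Introduction

For bounded $V:\{1,2,\dots\}\to\mathbb R$ and $\theta\in\mathbb R$, consider on $\ell^2(\{1,2,\dots\})$ the operator
$$(H_\theta u)(n)=u(n+1)+u(n-1)+V(n)u(n),\qquad u(0)=\theta u(1).$$
Let $\sigma_\theta$ be the spectral measure of the first basis vector, which is cyclic. A *solution* at energy $E$ satisfies $u(n+1)+u(n-1)+V(n)u(n)=Eu(n)$, with no boundary condition imposed. Let $t_n(E)$ be the norm of the transfer matrix from $0$ to $n$.

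### Previous results

**Finitely many values.** Kotani [K] proved that aperiodic ergodic potentials with finitely many values have positive Lyapunov exponent at almost every energy. This gives pure point spectrum for almost every realization and almost every $\theta$, but says nothing about a prescribed sequence. For prescribed sequences, Remling [R] proved that there is no absolutely continuous spectrum unless $V$ is eventually periodic. His theorem does not distinguish point spectrum from singular continuous spectrum.

Bourgain [B] proved $\limsup n^{-1}\log t_n(E)>0$ for almost every $E$ for the Möbius potential and a related class. He remarked that localization "remains open and is probably difficult".

For the indicator of the primes, studied numerically in [dOP], Damanik, Sütő and Tcheremchantsev [DST, §4] predicted pure point spectrum for almost every boundary condition. They noted that the available methods could not decide this.

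**Sparse barriers.** For barriers of height $v$ at the sites $\gamma^n$, Zlatoš [Z] proved fractional bounds on the spectral dimension when $v$ is small and $\gamma$ is large. He obtained the exact dimension, and a transition to point spectrum, only after randomizing the sites. For a deterministic analogue, a transition was derived in [MWGA] from an unproved equidistribution hypothesis. That hypothesis was verified in [CMW], again for random sites.

### New results

Say that $V$ has period $p$ on an interval if $V(n+p)=V(n)$ whenever both sites lie in the interval. Define
$$\kappa(N)=\min\{q:\ [1,N]\text{ splits into at most $q$ intervals, on each of which $V$ has a period}\le q\}.$$
Then $\kappa$ is bounded exactly when $V$ is eventually periodic.

**Theorem A.** *Let $V$ take finitely many values. Suppose that for some $\varepsilon>0$ and all large $N$,*
$$\kappa(N)\ge \exp\big((\log N)^\varepsilon\big).\tag{1}$$

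1. *For almost every $E\in\mathbb R$ we have $\log t_n(E)/(\log n)^p\to\infty$ for every $p$, and there is a solution with $|u(n)|+|u(n+1)|=t_n(E)^{-1+o(1)}$.*
2. *For almost every $\theta$, the operator $H_\theta$ has pure point spectrum, and each eigenfunction is $O(\exp(-(\log n)^p))$ for every $p$.*

**Corollary B.** *The conclusions of Theorem A hold in the following cases, for every $v\ne0$:*

- *(a) $V$ is $v$ times the indicator of the primes, the indicator of the squarefree numbers, or the Möbius function;*
- *(b) $V$ is $v$ times the Liouville function;*
- *(c) $V$ takes finitely many values, and its support $x_1<x_2<\cdots$ satisfies $x_n^\varepsilon\le x_{n+1}-x_n\le x_n^{1-\varepsilon}$ for some $\varepsilon>0$ and all large $n$.*

Part (a) proves the prediction of [DST]. In (a) and (c) the spectrum contains $[-2,2]$, so by [G, dRMS] "almost every $\theta$" cannot be replaced by "every $\theta$". For the Möbius function, Theorem A and [B] show that the eigenfunctions are exponentially small along a subsequence. We do not prove exponential decay at all sites, or localization for a specified $\theta$.

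Condition (1) cannot be weakened to growth faster than every power of $\log N$.

**Proposition C.** *There is a $\{0,1\}$-valued $V$ with $\kappa(N)/(\log N)^p\to\infty$ for every $p$ such that, for almost every $\theta$, the interval $[-2,2]$ lies in the spectrum and contains no eigenvalue.*

For equal barriers with increasing gaps we find the exact growth rate. Put
$$L(E)=\tfrac12\log\Big(1+\frac{v^2}{4-E^2}\Big),\qquad |E|<2.$$

**Theorem D.** *Let $V=v\neq0$ at sites $x_1<x_2<\cdots$ and $V=0$ elsewhere. Suppose that the gaps $x_{n+1}-x_n$ are eventually strictly increasing. Then*
$$\lim_{n\to\infty}n^{-1}\log t_{x_n}(E)=L(E)\quad\text{for almost every }E\in(-2,2).\tag{2}$$
*Suppose also that $x_n^{1/n}\to\gamma\in[1,\infty)$, and let $\mathcal J=\{E\in(-2,2):2L(E)<\log\gamma\}$. For almost every $\theta$, the measure $\sigma_\theta$ is pure point on $[-2,2]\setminus\mathcal J$ and purely singular continuous on $\mathcal J$, with*
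$$\lim_{\eta\downarrow0}\frac{\log\sigma_\theta((E-\eta,E+\eta))}{\log\eta}=1-\frac{2L(E)}{\log\gamma}\quad\text{for $\sigma_\theta$-a.e. }E\in\mathcal J.$$

For $x_n=\lfloor\gamma^n\rfloor$ with any $\gamma>1$, this is [Z, Theorem 6.3] with the randomness removed. The mobility edges are $\pm\sqrt{4-v^2/(\gamma-1)}$ when $v^2<4(\gamma-1)$.

### Method

Suppose the transfer matrices grow slowly on a set $A$ of energies. We show that $V$ then uses only polynomially many words of a given length, apart from a few sites (§3). If $A$ is close to a union of few intervals, we also show that at all but a few sites the next value of $V$ is determined by its recent past (§4). Together these facts make $V$ piecewise periodic. A pigeonhole argument over scales supplies the required regularity of $A$ (§5).

Several ingredients have antecedents. The prediction step is a quantitative relative of Remling's oracle theorem and the Breimesser–Pearson theorem [BP] behind it. Lemma 3 uses Carleman's recovery formula. The entropy argument is in the spirit of Ledrappier [Le]. Weak-type resolvent bounds were used for deterministic localization in [KMP]. The proof of Theorem D uses the Prüfer variables of [KLS] and a form of Herman's mean value argument [H].

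## 2. Three analytic lemmas

In §§2–5, fix a finite alphabet $\mathcal A\subset\mathbb R$ containing the values of $V$, and a compact interval $I$. Unless stated otherwise, constants $C,c>0$ depend only on $\mathcal A$ and $I$. For a word $w=w_1\cdots w_n$, put
$$T_w(z)=S_{w_n}(z)\cdots S_{w_1}(z),\qquad S_b(z)=\begin{pmatrix}z-b&-1\\1&0\end{pmatrix}.$$
Write $V(x,y]$ for the word $V(x+1)\cdots V(y)$, and $T(y,x)=T_{V(x,y]}$. Thus $t_n=\|T(n,0)\|$. For measurable $A\subset I$, the *cost* of a word is
$$\ell_A(w)=\int_A\log\|T_w(E)\|\,dE\ \ge0 .$$

**Lemma 1 (cancellation is rare).** *There is $C_0>0$ such that $\ell_A(b)\le C_0$ for all letters $b$, and*
$$\ell_A(u)+\ell_A(w)\le\ell_A(uw)+C_0\tag{3}$$
*for all words $u,w$ and all measurable $A\subset I$. Moreover, for almost every $E\in I$ there is $c(E)>0$ with*
$$t_n(E)\ge c(E)\,n^{-15}\,t_m(E)\qquad(1\le m\le n).\tag{4}$$

*Proof.* Let $H_w$ be the finite Jacobi matrix with diagonal $w$ and off-diagonal entries $1$. Put $D_w=\det(E-H_w)$ and $D_\emptyset=1$. If $w=w'bw''$, then $D_{w'}D_{w''}/D_w$ is a diagonal entry of $(E-H_w)^{-1}$. By Boole's equality, its modulus exceeds $s$ on a set of measure $2/s$.

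The nonzero entries of $T_w$ are, up to sign, $D_w$ and the determinants obtained by deleting the first letter, the last letter, or both. So for $s\ge1$ we have $\|T_w\|\le2s^2|D_w|$ outside a set of measure $6/s$. Writing $w=bw'$, we get
$$\|T_u\|\|T_w\|\le C\|T_u\|\|T_{w'}\|\le Cs^4|D_uD_{w'}|\le Cs^5|D_{uw}|\le Cs^5\|T_{uw}\|$$
on $I$, outside a set of measure $14/s$. Integrating this tail bound gives (3). For (4), take $u=V(0,m]$, $w=V(m,n]$ and $s=n^3$, and apply the Borel–Cantelli lemma. ∎

Matrices act on the Riemann sphere by Möbius transformations:
$$S_b(z)\xi=z-b-1/\xi,\qquad S_b(z)^{-1}\xi=1/(z-b-\xi).$$
The lower half-plane $\mathbb C_-$ is mapped into itself by $S_b(z)$ when $\operatorname{Im}z\le0$, and by $S_b(z)^{-1}$ when $\operatorname{Im}z\ge0$. The function $\chi(\xi)=(\xi+i)/(\xi-i)$ maps $\mathbb C_-$ onto the unit disc. For $\psi\in L^1(\mathbb R)$, let
$$\omega(\psi,h)=\sup_{|h'|\le h}\|\psi(\cdot+h')-\psi\|_1 .$$

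**Lemma 2 (forgetting the distant past).** *Suppose the words $u,u'$ end in the same $n\ge2$ letters. Let $\xi,\xi'\in\mathbb R\cup\{\infty\}$ and $\Psi(E)=\chi(T_u(E)\xi)-\chi(T_{u'}(E)\xi')$. For $\psi\in L^1(\mathbb R)$ and $0<h\le1$,*
$$\Big|\int\psi\Psi\,dE\Big|\le2\,\omega(\psi,h)+C\|\psi\|_1\frac{\log n}{nh}.$$

*Proof.* The function $\Psi$ is analytic and bounded by $2$ in $\mathbb C_-$. Fix $z=E-i\eta$. Let $\xi_j,\xi_j'$ be the two orbits after $j$ of the common letters. By continuity we may assume $\xi_0,\xi_0'\in\mathbb C_-$. Put
$$y_j=-\operatorname{Im}\xi_j,\qquad \alpha_j=|\xi_j|^2/y_j,\qquad q_j=|\xi_j-\xi_j'|/\sqrt{y_jy_j'},$$
with primed quantities defined likewise. Since $y_{j+1}=\eta+1/\alpha_j$,
$$q_{j+1}=q_j\big[(1+\eta\alpha_j)(1+\eta\alpha_j')\big]^{-1/2}.$$
Also $\alpha_{j+1}\ge y_{j+1}\ge1/\alpha_j$, so $(1+\eta\alpha_j)(1+\eta\alpha_{j+1})\ge(1+\eta)^2$. Since $y_j,y_j'\ge\eta$ for $j\ge1$, we have $q_2\le2\eta^{-2}$. Therefore
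$$|\Psi(E-i\eta)|\le\frac{2|\xi_n-\xi_n'|}{(1+y_n)(1+y_n')}\le\frac{q_n}2\le\eta^{-2}(1+\eta)^{3-n}.$$
For $\eta=4n^{-1}\log n$ this is at most $C/n$.

Let $P_\eta$ be the Poisson kernel, so that $P_\eta*\Psi=\Psi(\cdot-i\eta)$. Then
$$\Big|\int\psi\Psi\Big|\le2\|\psi-P_\eta*\psi\|_1+C\|\psi\|_1/n.$$
Finally, $\|\psi-P_\eta*\psi\|_1\le\omega(\psi,h)+2\|\psi\|_1\eta/h$. ∎

Define $f_w(z)=\chi\big(T_w(z)^{-1}(-i)\big)$. This function is analytic and bounded by $1$ for $\operatorname{Im}z\ge0$.

**Lemma 3 (reading the next letter).** *There are $\delta\in(0,1)$, points $\beta_b\in\mathbb C$ $(b\in\mathcal A)$ at mutual distances at least $20\delta$, and a constant $C_*$, with the following property. Let*
$$0<a\le1,\qquad \Lambda=e^{C_*/a}.$$
*For every measurable $A\subset I$ with $|A|\ge a$ there is a function $\varphi$ with $|\varphi|\le\Lambda\mathbf 1_A$ such that*
$$\Big|\int\varphi f_w\,dE-\beta_{w_1}\Big|\le2\delta\quad\text{for all words $w$ of length at least }2,\tag{5}$$
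$$\omega(\varphi,h)\le\Lambda\big(h+\omega(\mathbf 1_A,h)\big)^{1/2}\quad\text{for }0<h\le1.\tag{6}$$

*Proof.* If $w$ has length at least $2$, then $T_w(iY)^{-1}(-i)=1/(iY-w_1-\xi)$ with $\xi\in\mathbb C_-$ and $|\xi|\le1/Y$. Put $\beta_b=\chi(1/(iY-b))$ and $\delta=2Y^{-3}$. Since $\chi$ is $2$-Lipschitz on $\mathbb C_-$, we have $|f_w(iY)-\beta_{w_1}|\le\delta$. As $|\beta_b-\beta_{b'}|\sim2|b-b'|Y^{-2}$ for $Y\to\infty$, a large fixed $Y$ gives the required separation.

Let $P$ be the Poisson kernel of the point $iY$, and set
$$U(z)=\frac1{\pi i}\int_A\frac{dE}{E-z}.$$
In the upper half-plane $0\le\operatorname{Re}U\le1$, with boundary values $\mathbf 1_A$, and $\operatorname{Re}U(iY)\ge ca$. Put
$$s=\frac{\log(1/\delta)}{ca},\qquad \varphi=\mathbf 1_A\,P\,e^{s(U-U(iY))}.$$
The Poisson formula gives $f_w(iY)=\int_{\mathbb R}Pe^{s(U-U(iY))}f_w\,dE$. The complement of $A$ contributes at most $e^{-sca}=\delta$, which proves (5). Also $|\varphi|\le e^s$.

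The boundary values of $\operatorname{Im}U$ are the Hilbert transform of $\mathbf 1_A$. Hence $\|U(\cdot+h')-U\|_2\le2\,\omega(\mathbf 1_A,h)^{1/2}$ for $|h'|\le h$. The map $\zeta\mapsto e^{s\zeta}$ is $se^s$-Lipschitz on $\operatorname{Re}\zeta\le1$, and $\varphi$ is supported in $I$. Cauchy–Schwarz now gives (6) with $C(1+s)e^s$ in place of $\Lambda$. Choose $C_*$ large. ∎

We are free to enlarge $C_*$, and the constants $C$ in §§3–4 do not depend on it. So we may assume there that $\Lambda$ exceeds any given constant.

## 3. There are few words of bounded cost

Let $d\nu=d\xi/(\pi(1+\xi^2))$ be harmonic measure at $-i$. For real $E$, the image of $\nu$ under $T_w(E)^{-1}$ has density
$$\rho_w(E,\xi)=\frac{\|(\xi,1)\|^2}{\|T_w(E)(\xi,1)\|^2}\le\|T_w(E)\|^2$$
with respect to $\nu$. Since $T_uT_{uw}^{-1}=T_w^{-1}$, the Poisson formula gives
$$\int\chi(T_u(E)\xi)\,\rho_{uw}(E,\xi)\,d\nu(\xi)=\int\chi(T_w(E)^{-1}\xi)\,d\nu(\xi)=f_w(E).\tag{7}$$

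**Lemma 4.** *Let $A\subset I$, $|A|\ge a$ and $G\ge2$. The set $\mathcal W$ of words of length $G$ with $\ell_A(w)\le4C_0$ has at most $G^{\Lambda^3}$ elements.*

*Proof.* For $\mathcal U\subset\mathcal W$, let $\mathcal U_u$ be the set of its words that begin with $u$. Call every nonempty set *$0$-branching*. Call $\mathcal U$ *$(d+1)$-branching* if there are a word $u$ and letters $b\ne b'$ such that $\mathcal U_{ub}$ and $\mathcal U_{ub'}$ are both $d$-branching.

For a family $\rho(E,\cdot)$ of probability densities with respect to $\nu$, put
$$\operatorname{Ent}\rho=\int_A\int\rho\log\rho\,d\nu\,dE\ \ge0.$$
Fix a letter $b_*$. We claim that if $\mathcal U$ is $d$-branching, then some convex combination $\rho$ of the functions $\rho_{wb_*}$, $w\in\mathcal U$, satisfies
$$\operatorname{Ent}\rho\le10C_0-cd\Lambda^{-2}.\tag{8}$$
For $d=0$ this holds because $\operatorname{Ent}\rho_{wb_*}\le2\ell_A(wb_*)\le10C_0$.

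For the induction step, let $\rho,\rho'$ be the combinations for $\mathcal U_{ub},\mathcal U_{ub'}$. By (7) and (5), the numbers
$$\iint\varphi\,\chi(T_u\xi)\,\rho\,d\nu\,dE\quad\text{and}\quad\iint\varphi\,\chi(T_u\xi)\,\rho'\,d\nu\,dE$$
lie within $2\delta$ of $\beta_b$ and $\beta_{b'}$ respectively. Hence $\int_A\|\rho-\rho'\|_{L^1(\nu)}\,dE\ge16\delta/\Lambda$. Apply Pinsker's inequality to $\rho$ and $\rho'$ relative to their average, and then Cauchy–Schwarz:
$$\frac{\operatorname{Ent}\rho+\operatorname{Ent}\rho'}2-\operatorname{Ent}\frac{\rho+\rho'}2\ge\frac18\int_A\|\rho-\rho'\|_{L^1(\nu)}^2\,dE\ge c\Lambda^{-2}.$$
This proves (8). Consequently $\mathcal W$ is not $(d+1)$-branching for some $d\le C\Lambda^2$.

It remains to show that a set $\mathcal U$ which is not $(d+1)$-branching has at most $(G\,\#\mathcal A)^d$ elements. This is clear for $d=0$. For $d\ge1$, each $u$ has at most one extension $ub$ with $\mathcal U_{ub}$ $d$-branching. Build a word $w^*$ letter by letter, choosing that extension whenever it exists. Every other word of $\mathcal U$ departs from $w^*$ into one of $G(\#\mathcal A-1)$ sets that are not $d$-branching. By induction,
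$$\#\mathcal U\le1+G(\#\mathcal A-1)(G\,\#\mathcal A)^{d-1}\le(G\,\#\mathcal A)^d.\qquad∎$$

## 4. Slow growth forces piecewise periodicity

**Lemma 5.** *Let $X\subset\{0,\dots,N\}$, $G\ge\max(5,(\log N)^2)$ and $J\ge0$. If $\#X>G^{2J}$, then $X$ contains points $x<n_0<\dots<n_J$ with $n_j-x\ge G(n_{j-1}-x)$ for $1\le j\le J$.*

*Proof.* The case $J=0$ is trivial. For $J\ge1$, let $n_J=\max X$ and
$$X_i=\{n\in X:(1+1/G)^i\le n_J-n<(1+1/G)^{i+1}\}.$$
At most $1+2G\log N\le G^2-1$ of these sets are nonempty. So some $X_i$ has more than $G^{2J-2}$ elements. Choose $x,n_0,\dots,n_{J-1}\in X_i$ by induction. Then $n_J-x\ge G\operatorname{diam}X_i\ge G(n_{J-1}-x)$. ∎

**Proposition 6.** *Let $N\ge3$ and $K,M\ge1$. Let $A\subset I$ satisfy $|A|\ge a$ and*

- *$t_n(E)\le e^K$ for all $E\in A$ and $n\le N$;*
- *$|A\triangle A_0|\le\Lambda^{-3}$ for some union $A_0$ of at most $M$ intervals.*

*Then*
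$$\kappa(N)\le K\,(M+\log N)^{\exp(\Lambda^3)}.$$

*Proof.* Let $\varphi$ be given by Lemma 3, and put
$$J=\lceil e^{\Lambda^2}\rceil,\qquad G=\lceil J^4(M+\log N)^2\rceil .$$

*Step 1: a predictor.* For words $w$ of length $G$, define
$$\mathcal O(w)=\int\varphi(E)\,\chi(T_w(E)\infty)\,dE.$$
With $h=\Lambda^{-3}/M$ we have $\omega(\mathbf 1_A,h)\le4\Lambda^{-3}$. By (6) and Lemma 2, for every word $u$,
$$\Big|\int\varphi\,\chi(T_{uw}\infty)\,dE-\mathcal O(w)\Big|\le C\Lambda^{-1/2}+C\Lambda^4MG^{-1/2}\le\delta.\tag{9}$$

*Step 2: cutting into blocks.* Starting from the left, cut $(0,N]$ into blocks, closing a block as soon as its cost reaches $2C_0$. The last block may be incomplete. Every prefix of a block costs at most $3C_0$. By (3), every subword of a block costs at most $4C_0$.

Again by (3), the first $m$ complete blocks together cost at least $mC_0$. That cost is at most $K|I|$, so there are at most $CK$ blocks.

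Call $n$ *interior* to the block $(y,y']$ if $y+G\le n\le y'-2$. Call an interior $n$ an *error* if
$$\big|\mathcal O(V(n-G,n])-\beta_{V(n+1)}\big|>5\delta.$$

*Step 3: a block has at most $G^{2J}$ errors.* Suppose $(y,y']$ has more. Choose errors $x<n_0<\dots<n_J$ by Lemma 5. For $1\le j\le J$, put $d_j=n_j-x\ge G$ and
$$\Psi_j(E,\xi)=\chi(T(n_j,x)\xi)-\chi(T(n_j,x)\infty).$$
We show that these functions are almost orthogonal, yet all correlate with one function.

Let $\rho=\rho_{V(x,y']}$. By (7) and (5), $\iint\varphi\,\chi(T(n_j,x)\xi)\,\rho\,d\nu\,dE$ is within $2\delta$ of $\beta_{V(n_j+1)}$. Since $n_j$ is an error, (9) gives
$$\Big|\iint\varphi\,\Psi_j\,\rho\,d\nu\,dE\Big|>2\delta.$$
Put $B=\exp(8C_0\Lambda/\delta)$ and $A'=\{E\in A:\|T(y',x)\|\le B\}$. By Step 2, $|A\setminus A'|\le\delta/(2\Lambda)$. Thus $\Phi=\varphi\mathbf 1_{A'}\rho$ satisfies
$$\Big|\iint\Phi\Psi_j\,d\nu\,dE\Big|>\delta,\qquad \|\Phi\|_{L^2(dE\,d\nu)}\le C\Lambda B.\tag{10}$$

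Fix $\xi$. As a function of $E$, each term of $\Psi_j$ is a Blaschke product for $\mathbb C_-$ of degree at most $d_j$. So $\mathbf 1_I\overline{\Psi_j}$ has total variation at most $Cd_j$. For $j<l$, apply Lemma 2 to $\Psi_l$, with $\psi=\mathbf 1_I\overline{\Psi_j}$ and $h=G^{-1/4}/d_j$. Since $d_l\ge Gd_j$ and $\log N\le G^{1/2}$,
$$\Big|\int_I\overline{\Psi_j}\Psi_l\,dE\Big|\le Cd_jh+C\frac{\log N}{d_lh}\le CG^{-1/4}\le \frac CJ.$$
Hence $\|\sum_j\epsilon_j\Psi_j\|\le C\sqrt J$ in $L^2(I\times\mathbb R,dE\,d\nu)$ whenever all $|\epsilon_j|=1$. Choose the $\epsilon_j$ to align the integrals in (10). This gives $\delta J\le C\Lambda B\sqrt J$, so $J\le e^{C\Lambda}$, contrary to the choice of $J$.

*Step 4: periodicity.* Call $n\in[0,N)$ *good* if it is interior to a block and is not an error. At most $CKG^{2J}$ sites are not good.

If $n$ is good, the word $w^{(n)}=V(n-G,n]$ lies in the set $\mathcal W$ of Lemma 4. Moreover, $V(n+1)$ is the unique letter $b$ with $|\mathcal O(w^{(n)})-\beta_b|\le5\delta$. Along a run of consecutive good sites, $w^{(n)}$ therefore follows an orbit of a single map and stays in $\mathcal W$. So after at most $\#\mathcal W$ initial terms, $V(n+1)$ has a period at most $\#\mathcal W$ on the run.

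Split each run into these two pieces, and use a singleton for each remaining site. This gives
$$\kappa(N)\le\max\big(G^{\Lambda^3},\,CKG^{2J}\big)\le KG^{3J}.$$
Since $G\le(M+\log N)^{C\Lambda^2}$, the proposition follows. ∎

## 5. Proof of Theorem A

Assume (1), with $\varepsilon\le1$.

**The set of slow growth is small.** Let $K$ be an integer, large in terms of $V$ and $\varepsilon$, with $\log K\ge\exp(\Lambda^3)$. The sets
$$A(N)=\{E\in I:t_n(E)\le e^K\text{ for all }n\le N\}$$
decrease with $N$. The condition $t_n\le e^K$ is equivalent to $\|T(n,0)\|_{HS}^2\le e^{2K}+e^{-2K}$, a polynomial inequality of degree $2n$. So for $N\ge2$, $A(N)$ is a union of at most $N^3$ intervals.

Put
$$N_0=K,\qquad N_{i+1}=\big\lceil\exp\big((\log N_i)^{3/\varepsilon}\big)\big\rceil,\qquad m=\lceil\Lambda^4\rceil.$$
Since $m\Lambda^{-3}>|I|$, some $i<m$ has $|A(N_i)\setminus A(N_{i+1})|\le\Lambda^{-3}$. Suppose $|A(N_{i+1})|\ge a$. Then Proposition 6 applies with $A=A(N_{i+1})$ and $A_0=A(N_i)$, and together with (1) it gives
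$$(\log N_i)^3\le\log\kappa(N_{i+1})\le\log K+\log K\cdot\log(N_i^3+\log N_{i+1})\le5(\log N_i)^2.$$
This is false for large $K$. Hence
$$|A(N_m)|<a,\qquad \log\log N_m\le(4/\varepsilon)^m\log\log K.\tag{11}$$

**Growth at every scale.** For large $j$, apply (11) with $a=j^{-2}$ and $K=K_j=\lceil\exp\exp\exp(j^3)\rceil$. Here $\Lambda=e^{C_*j^2}$, so the conditions on $K$ hold. The resulting $N_m$ is at most
$$R_j=\exp\exp\exp\exp(C'j^2),$$
where $C'$ is independent of $j$.

By Borel–Cantelli, for almost every $E\in I$ and all large $j$, some $n\le R_j$ has $t_n(E)>e^{K_j}$. By (4),
$$\log t_n(E)\ge K_j-15\log n-C(E)\qquad(R_j\le n<R_{j+1}).$$
In this range $\log\log n\le\exp\exp(C'(j+1)^2)=o(\log K_j)$. Thus $\log t_n(E)/(\log n)^p\to\infty$ for every $p$.

**The decaying solution.** We use a standard estimate from the proof of [LS, Theorem 8.1]. Suppose $B_n\in SL_2(\mathbb R)$, $\sup\|B_{n+1}B_n^{-1}\|<\infty$ and $\sum\|B_n\|^{-2}<\infty$. Then there is a unit vector $e$ with
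$$\|B_n\|^{-1}\le\|B_ne\|\le\|B_n\|^{-1}+C\|B_n\|\sum_{l\ge n}\|B_l\|^{-2}.\tag{12}$$
Indeed, the most contracted directions of $B_n$ and $B_{n+1}$ make an angle $O(\|B_n\|^{-2})$, and $e$ is their limit.

Take $B_n=T(n,0)$. For $0<\alpha<1$, (4) and the growth just proved give
$$\sum_{l\ge n}t_l^{-2}\le C(E)\,t_n^{-2+\alpha}\sum_{l\ge1}l^{30}t_l^{-\alpha}\le C(E,\alpha)\,t_n^{-2+\alpha}.$$
So $\|T(n,0)e\|=t_n^{-1+o(1)}$. Since $I$ was arbitrary, part 1 follows.

**The spectrum.** Let $Z$ be a Borel null set outside which part 1 holds. Spectral averaging [SW] states that $\int\sigma_\theta\,d\theta$ is Lebesgue measure. Hence $\sigma_\theta(Z)=0$ for almost every $\theta$.

Let $u_E$ be the solution with $u_E(1)=1$ and $u_E(0)=\theta$. The functions $E\mapsto u_E(n)$, $n\ge1$, are orthonormal in $L^2(\sigma_\theta)$. Therefore $u_E(n)=O(n)$ for $\sigma_\theta$-almost every $E$. If also $E\notin Z$, the Wronskian of $u_E$ with the decaying solution tends to zero. The Wronskian is constant, so the two solutions are proportional.

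Thus $\sigma_\theta$ is carried by eigenvalues. Every eigenvalue is an atom of $\sigma_\theta$ and so lies outside $Z$. This proves part 2. ∎

## 6. Examples and sharpness

*Proof of Corollary B.* Let $q=\kappa(N)$, and fix a partition as in the definition of $\kappa$.

(a) The support of $V$ consists of squarefree numbers. Among $(p+1)^2$ consecutive terms of a progression with difference $p$, one is divisible by $(p+1)^2$ (compare [B, Lemma 1]). So a piece with period $p$ that meets the support has length less than $p(p+1)^2\le4q^3$. The support contains all primes, so $4q^4\ge cN/\log N$.

(b) Let $\lambda$ be the Liouville function. Some piece has length at least $N/q$; let $p\le q$ be its period. Then $\lambda(pm)=\lambda(p)\lambda(m)$ is constant for $pm$ in this piece. So $\lambda$ is constant on at least $N/q^2-1$ consecutive integers in $[1,N]$. The classical bound $\sum_{n\le x}\lambda(n)=O(xe^{-c\sqrt{\log x}})$ gives $q\ge e^{c'\sqrt{\log N}}$ for large $N$.

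(c) The interval $[N/2,N]$ contains at least $cN^\varepsilon$ points of the support, at mutual distances at least $cN^\varepsilon$. A piece with smaller period contains at most one of them. Hence $q\ge cN^\varepsilon$. ∎

*Proof of Proposition C.* Let $(P_0,P_1,P_2)=(8,16,32)$, $P_{j+3}=2^{P_j}$ and $N_j=P_j^2$. The $P_j$ are increasing powers of $2$, and $\log P_{j+1}/\log P_j\to\infty$. Put $V=1$ at the multiples of $P_j$ in $(N_j,N_{j+1}]$, and $V=0$ elsewhere. The long runs of zeros put $[-2,2]$ in the spectrum.

For $N_{j+1}\le N<N_{j+2}$, the argument in (c) gives $\kappa(N)\ge P_j$, whereas $\log N\le2P_{j-1}$. Thus $\kappa(N)/(\log N)^p\to\infty$ for every $p$.

At $E=2\cos k$, the transfer matrix over one period of the $j$th stretch has norm at most $C(k)$ and trace
$$2\cos(P_jk)-\sin(P_jk)/\sin k.$$
Since $P_{j+1}/P_j\to\infty$, Weyl's metric theorem shows that $(P_jk,\dots,P_{j+3}k)$ is equidistributed modulo $2\pi$ for almost every $k$. So for infinitely many $j$, the four corresponding traces lie in $[-1,1]$. All powers of those four matrices are then bounded by $C(k)$.

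For such $j$ we have $t_n\le C(k)^{N_j}$ for all $n\le N_{j+4}=4^{P_{j+1}}$. Since $P_{j+1}/N_j\to\infty$, it follows that $\sum t_n^{-2}=\infty$. As in [SS], the bound $\|T(n,0)e\|\ge t_n^{-1}$ for unit vectors $e$ excludes nonzero $\ell^2$ solutions. Spectral averaging finishes the proof. ∎

## 7. Proof of Theorem D

### The growth rate

Write $E=2\cos k$, with $k$ in a compact interval $I_0\subset(0,\pi)$. Constants now depend on $I_0$ and $v$. Put
$$g_n=x_{n+1}-x_n,\qquad s=\frac v{2\sin k},\qquad r=\frac{is}{1-is},\qquad F_k(b)=\frac{(1+is)b-is}{1-is+isb}.$$
For real $k$, $F_k$ is an automorphism of the unit disc and $1+s^2=e^{2L(E)}$. So there are $y_0,C_1>0$ and $r_0<1$ such that
$$|r|\le r_0,\qquad |F_k(b)|\le e^{C_1|\operatorname{Im}k|}\qquad(\operatorname{Re}k\in I_0,\ |\operatorname{Im}k|\le y_0,\ |b|\le1).$$
Discarding finitely many barriers does not affect (2). We may therefore assume $C_1\le g_1<g_2<\cdots$.

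For a nonzero real solution $u$, the quantity $u(x+1)-e^{-ik}u(x)$ has modulus comparable to $|u(x)|+|u(x+1)|$. It is multiplied by $e^{ik}$ at each site where $V=0$. Put $W_n=e^{ik}u(x_n)-u(x_n-1)$. A direct computation gives
$$W_{n+1}=e^{ikg_n}\big((1+is)W_n-is\overline{W_n}\big).$$
With $b_n=W_n/\overline{W_n}$ and $\zeta_n=e^{2ikg_n}$, this becomes
$$b_{n+1}=\zeta_nF_k(b_n),\qquad |W_{n+1}|=e^{L(E)}\,|1+rb_n|\,|W_n|.\tag{13}$$
The choices $W_1=1$ and $W_1=i$ give a basis of solutions, with $b_1=\pm1$. So it suffices to prove, for each choice, that
$$\Sigma_N(k):=\sum_{n\le N}\operatorname{Re}h_n=o(N)\quad\text{for a.e. }k\in I_0,\qquad h_n=\log(1+rb_n).$$

*Step 1: the mean is small.* The recursion (13) continues $b_n$ analytically to $k+iy$, $0\le y\le y_0$. By induction, $|b_n(k+iy)|\le e^{-g_{n-1}y}$ for $n\ge2$. Also $|h_n|\le C|b_n|$. Cauchy's theorem on the rectangle over $I_0$ gives $|\int_{I_0}h_n\,dk|\le C/g_{n-1}\le C/n$. Hence
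$$\Big|\int_{I_0}\Sigma_N\,dk\Big|\le C\log N.\tag{14}$$

*Step 2: almost orthogonality.* Treat the $\zeta_j$ in (13) as independent variables. On the polydisc $|\zeta_j|\le e^{-C_1|\operatorname{Im}k|}$ we have $|b_n|\le1$, so $h_n$ is analytic and bounded by $C$ there. Expand $h_n=\sum_{m\ge0}h_{n,m}$ into homogeneous polynomials in $\zeta$. Their coefficients are analytic in $k$, and $h_{n,0}=0$ for $n\ge2$.

By the chain rule, $\partial h_n/\partial\zeta_j$ is divisible by $\zeta_{j+1}\cdots\zeta_{n-1}$. So $h_{n,m}$ involves only the variables $\zeta_j$ with $n-m\le j<n$. Cauchy's estimate and homogeneity give, for $m\ge1$ and all $\zeta$,
$$|h_{n,m}|\le C\Big(e^{C_1|\operatorname{Im}k|}\max_{n-m\le j<n}|\zeta_j|\Big)^m.$$
Now substitute $\zeta_j=e^{2ikg_j}$. Suppose $D=n-n'-m-C_1\ge1$. At height $y\in[0,y_0]$, the analytic function $h_{n,m}(k)\overline{h_{n',m}(\bar k)}$ is bounded by
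$$C\exp\big(-2my(g_{n-m}-g_{n'}-C_1)\big)\le Ce^{-Dy}.$$
By Cauchy's theorem its integral over $I_0$ is $O(1/D)$. Using the trivial bound for the remaining pairs, we get
$$\int_{I_0}\Big|\sum_{n\le N}h_{n,m}\Big|^2dk\le CN(m+\log N).\tag{15}$$

*Step 3: an upper bound by damping.* For real $k$, replace each $\zeta_j$ by $\tau\zeta_j$, and put $Q(\tau)=\prod_{n\le N}(1+rb_n)$. Then $b_n=p_n/q_n$, where $(p_1,q_1)=(b_1,1)$ and
$$q_{n+1}=q_n+rp_n,\qquad p_{n+1}=\tau\zeta_n\frac{(1+is)p_n-isq_n}{1-is}.$$
So $Q=q_{N+1}$ is a polynomial of degree at most $N$. It has no zeros in $|\tau|\le1$, because $|rb_n|<1$ there.

For $|z|\ge1$ and $0<\tau<1$ we have $|\tau-z|\ge\tau|1-z|$. Hence $|Q(1)|\le\tau^{-N}|Q(\tau)|$. With $\tau=e^{-\alpha}$ this gives
$$\Sigma_N\le N\alpha+\sum_{m\ge0}e^{-\alpha m}\Big|\sum_{n\le N}h_{n,m}\Big|.$$
By (15), the choice $\alpha=N^{-1/5}$ yields
$$\int_{I_0}\max(\Sigma_N,0)\,dk\le CN\alpha+C\alpha^{-3/2}\sqrt{N\log N}\le CN^{5/6}.$$
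Together with (14), this shows $\int_{I_0}|\Sigma_N|\,dk\le CN^{5/6}$. So $\Sigma_N/N\to0$ almost everywhere along $N=j^{12}$. The increments of $\Sigma_N$ are bounded, so the full sequence converges. This proves (2).

### Spectral type and dimension

Suppose (2) holds at $E$. By (12) with $B_n=T(x_n,0)$, one solution has $|W_n|=e^{-(L(E)+o(1))n}$. By constancy of the Wronskian, every independent solution has $|W_n|=e^{(L(E)+o(1))n}$. The first solution is therefore subordinate.

By subordinacy theory [GP, JL], $\sigma_\theta$ gives no weight to energies at which a subordinate solution exists but violates the boundary condition. Combining this with spectral averaging, we find that for almost every $\theta$ and $\sigma_\theta$-almost every $E\in[-2,2]$:

- $|E|<2$ and $2L(E)\ne\log\gamma$;
- (2) holds at $E$;
- the decaying solution satisfies the boundary condition.

If $2L(E)>\log\gamma$, that solution is in $\ell^2$. This proves the assertion about point spectrum.

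Now let $\beta=2L(E)/\log\gamma\in(0,1)$. Let $u_1$ be the decaying solution and $u_2$ an independent one. With $\|u\|_X^2=\sum_{n\le X}u(n)^2$, interpolated linearly in $X$,
$$\|u_1\|_X^2=X^{1-\beta+o(1)},\qquad\|u_2\|_X^2=X^{1+\beta+o(1)}.$$
Let $m$ be the Borel transform of $\sigma_\theta$. For the standard normalized pair $u_1,u_2$, the Jitomirskaya–Last inequality [JL, Theorem 1.1] states that
$$|m(E+i\eta)|\asymp\|u_2\|_X/\|u_1\|_X\quad\text{when}\quad\|u_1\|_X\|u_2\|_X=1/(2\eta).$$
Thus $|m(E+i\eta)|=\eta^{-\beta+o(1)}$. Writing $\Delta_\eta=(E-\eta,E+\eta)$, we get
$$\sigma_\theta(\Delta_\eta)\le2\eta\,|m(E+i\eta)|=\eta^{1-\beta+o(1)}.$$
Summing this bound over dyadic scales gives $\int_{\mathbb R\setminus\Delta_\eta}|E'-E|^{-1}d\sigma_\theta(E')\le\eta^{-\beta+o(1)}$. Hence, for each fixed $\alpha>0$,
$$\eta^{-\beta(1+\alpha)+o(1)}=|m(E+i\eta^{1+\alpha})|\le\eta^{-1-\alpha}\sigma_\theta(\Delta_\eta)+\eta^{-\beta+o(1)}.$$
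The last term is negligible, so $\sigma_\theta(\Delta_\eta)\ge\eta^{(1-\beta)(1+\alpha)+o(1)}$. Letting $\alpha\to0$ shows that the local dimension is $1-\beta$. It lies strictly between $0$ and $1$, so $\sigma_\theta$ is purely singular continuous on $\mathcal J$. ∎
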